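\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
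\numberwithin{equation}{section}

\begin{document}

\title[Entanglement of the Calogero--Sutherland Ground State]
{The Calabrese--Cardy Formula for the Calogero--Sutherland Ground State}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the ground state of $N$ particles on a ring with inverse-square interaction, we study the reduced density matrix of an arc with chord length $D$. Conformal field theory predicts that its R\'enyi entropies grow like $\frac16(1+1/\alpha)\log D$. To our knowledge this had been established only at the free-fermion point. We prove it for every value of the coupling and every $0<\alpha\le\infty$, with an error $O((\log\log N)^3)$ when $\alpha\ne1$. In particular, the von Neumann entropy of a fixed fraction of the ring is $(\frac13+o(1))\log N$. We also obtain the Calabrese--Lefevre law for the eigenvalues on the logarithmic scale.
\end{abstract}

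\maketitle

\section{Introduction}

Let $N$ bosons move on the ring $\T=\R/N\Z$, so that their mean density is one, and let $\dd(x)=\frac N\pi|\sin(\pi x/N)|$ be the chord across an arc of length $x$. The Calogero--Sutherland Hamiltonian with coupling $\lambda>0$ is
\begin{align*}
-\sum_{j=1}^N\frac{\partial^2}{\partial x_j^2}+\sum_{1\le j<k\le N}\frac{2\lambda(\lambda-1)}{\dd(x_j-x_k)^2},
\end{align*}
acting on functions that vanish like $|x_j-x_k|^\lambda$ at collisions. Its ground state, found by B.~Sutherland \cite{suth}, is
\begin{align}
\label{eq:psi}
\psi(\bx)=Z^{-1/2}\prod_{1\le j<k\le N}\dd(x_j-x_k)^\lambda .
\end{align}
We regard $\psi$ as a normalized function of ordered configurations $0<x_1<\dots<x_N<N$. The probability measure $\Prob=\psi^2d\bx$ is the circular $\beta$-ensemble with $\beta=2\lambda$.

Cut the ring into the arcs $A=(0,\ell)$ and $B=(\ell,N)$, and put $D=\dd(\ell)$. Let $\cX$ be the disjoint union, over $K\ge0$, of the sets of ordered $K$-tuples in $A$, and define $\cY$ in the same way for $B$. Thus $L^2(\cX)$ and $L^2(\cY)$ are the Fock spaces of the two arcs. We write a configuration as $\bx=(X,Y)\in\cX\times\cY$, and set $\psi(X,Y)=0$ unless there are $N$ particles in total. The \emph{reduced density matrix} of $A$ is the operator $\Gamma$ on $L^2(\cX)$ with kernel
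\begin{align*}
\Gamma(X,X')=\int_{\cY}\psi(X,Y)\psi(X',Y)\,dY .
\end{align*}
Its eigenvalues $\mu_1\ge\mu_2\ge\dots\ge0$ sum to one. The \emph{R\'enyi entropies} are
\begin{align*}
S_\alpha=\frac1{1-\alpha}\log\Tr\Gamma^\alpha,\qquad S_1=-\Tr\Gamma\log\Gamma,\qquad S_\infty=-\log\mu_1 ,
\end{align*}
and they are non-increasing in $\alpha\in(0,\infty]$.

In a gapped spin chain the entropy $S_1$ of an interval is bounded, by a theorem of M.B.~Hastings \cite{hast}. For a critical system described by a conformal field theory of central charge $c$, the prediction is instead
\begin{align}
\label{eq:cc}
S_\alpha\sim\frac c6\Big(1+\frac1\alpha\Big)\log D .
\end{align}
This goes back to C.~Holzhey, F.~Larsen and F.~Wilczek \cite{hlw} and to G.~Vidal, J.I.~Latorre, E.~Rico and A.~Kitaev \cite{vlrk}, and was derived in this form by P.~Calabrese and J.~Cardy \cite{cc}. For the present model one expects $c=1$ at every coupling \cite{ky}. Numerical support for lattice versions of \eqref{eq:psi} is given in \cite{cs}.

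Formula \eqref{eq:cc} has been established for systems that reduce to free fermions, where $\Gamma$ is determined by a Toeplitz or Wiener--Hopf operator. See \cite{jk}, \cite{km}, \cite{lss} and the recent survey \cite{ps}. This includes the case $\lambda=1$ of \eqref{eq:psi}, see \cite{cmv}. For interacting systems there are area laws, which assume a spectral gap or rapid decorrelation \cite{hast}, \cite{aw}, \cite{oai}, and exact results for frustration-free chains that are not conformal \cite{bcmns}. We know of no earlier proof of \eqref{eq:cc} for the ground state of a model that does not reduce to free particles.

We prove \eqref{eq:cc} for all $\lambda$. Throughout, $L=\log N$ and $\tau=\log\log N$.

\begin{thm}
\label{thm:main}
Let $\lambda>0$ and $\alpha_0>0$. There exist $C$ and $N_0$ such that, for all $N\ge N_0$ and all arcs with $\log D\ge\tau^3$,
\begin{align}
\label{eq:main}
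\Big|S_\alpha-\frac16\Big(1+\frac1\alpha\Big)\log D\Big|&\le\frac{C\tau^3}{|1-1/\alpha|},\qquad \alpha_0\le\alpha\le\infty,\ \alpha\ne1,\\
\label{eq:vn}
\Big|S_1-\frac13\log D\Big|&\le C\tau^{3/2}(\log D)^{1/2}.
\end{align}
\end{thm}

Since all $\alpha>0$ are covered, the eigenvalues themselves can be read off. They follow the law predicted by P.~Calabrese and A.~Lefevre \cite{cl}.

\begin{cor}
\label{cor:eig}
Put $b=\frac16\log D$, and let $N\to\infty$ with $b/\tau^3\to\infty$. For each fixed $t>0$ and $n(t)=\lceil e^{2tb}\rceil$,
\begin{align*}
\log\mu_{n(t)}=-(1+t^2)\,b+o(b).
\end{align*}
\end{cor}

\begin{rem}
\begin{enumerate}
\item The fermionic ground state agrees with $\psi$ on ordered configurations, so the same results hold for it.
\item No smallness of $\lambda-1$ is needed, and the free-fermion result is not used. The coupling disappears because it only rescales the variables of a Gaussian kernel.
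\item The error in \eqref{eq:main} is expected to be $O(1)$, which we do not prove. In particular, our errors do not distinguish $D$ from $\min\{\ell,N-\ell\}$. They also depend on $N$, so the limit $N\to\infty$ at fixed $\ell$ is not covered.
\end{enumerate}
\end{rem}

The method comes from the work of P.~Hearnshaw \cite{hea} on the density matrices of atoms. There the wavefunction is viewed as a kernel, and its Jastrow factor is split into two weights and a cross factor. The cross factor is a multiplier on Schatten classes in the sense of M.S.~Birman and M.Z.~Solomyak \cite{bs77}, and variables on which it does not depend are integrated into the weights.

In our problem the cross factor carries all of the entanglement, and bounds in both directions are needed. We split it once more. The part coming from the ends of the arc becomes an invertible multiplier after $\cX\times\cY$ is divided into sufficiently fine rectangles. The remaining part depends only on $O(L\tau)$ Fourier coefficients of the counting function. Integrating out everything else leaves a kernel in these coefficients, and we show that it is comparable to a Gaussian kernel. For this we move the particles by diffeomorphisms of the ring, a device used by K.~Johansson \cite{joh} to study linear statistics, see also \cite{lam}. The spectrum of the Gaussian kernel is then found as for a free field \cite{cw}, \cite{hlw}.

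\medskip\noindent
\textbf{Notation}. We fix $p\in(0,1]$. Constants $C,c>0$, and those implied by $O(\cdot)$ and $\asymp$, depend only on $\lambda$ and $p$. We always assume that $N$ is large in terms of $\lambda$ and $p$, and that $\log D\ge\tau^3$. A \emph{rectangle} is a measurable set $E_A\times E_B\subset\cX\times\cY$ in which, for some $K$, every $X$ has $K$ particles and every $Y$ has $N-K$. A kernel and its integral operator are denoted by the same letter, and $\norm{\cdot}_q$ is the Schatten (quasi-)norm of Section \ref{sec:sp}.

\subsection{Proof of Theorem \ref{thm:main}}
As an operator from $L^2(\cY)$ to $L^2(\cX)$, the wavefunction satisfies $\psi\psi^*=\Gamma$. Hence
\begin{align}
\label{eq:tr}
\Tr\Gamma^\alpha=\norm{\psi}_{2\alpha}^{2\alpha},\qquad\mu_1=\norm{\psi}_\infty^2 .
\end{align}
Everything therefore rests on the next estimate, which is proved in Section \ref{sec:proof}.

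\begin{prop}
\label{prop:main}
Uniformly in $q\in[p,\infty]$,
\begin{align*}
\log\norm{\psi}_q=\Big(\frac1{3q^2}-\frac1{12}\Big)\log D+O(\tau^3).
\end{align*}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Taking $p=\min\{2\alpha_0,1\}$ and $q=2\alpha$ gives \eqref{eq:main}. For \eqref{eq:vn}, use $S_{1+\delta}\le S_1\le S_{1-\delta}$ with $\delta=\frac12(\tau^3/\log D)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:eig}]
For fixed $t>0$ we have $\log\Tr\Gamma^{1/t}=(t-1/t)b+o(b)$. Since $n\mu_n^{1/t}\le\Tr\Gamma^{1/t}$, the upper bound follows. For the lower bound take $t=t_1<r<t_2$. Then
\begin{align*}
\sum_{n\le n(t_1)}\mu_n^{1/r}\le n(t_1)^{1-t_1/r}\big(\Tr\Gamma^{1/t_1}\big)^{t_1/r},\qquad
\sum_{n>n(t_2)}\mu_n^{1/r}\le\mu_{n(t_2)}^{1/r-1/t_2}\Tr\Gamma^{1/t_2}.
\end{align*}
The logarithms of the right-hand sides are at most $(r-1/r-(t_i-r)^2/r)b+o(b)$, for $i=1$ and $i=2$ respectively. So both sums are negligible compared with $\Tr\Gamma^{1/r}$, and $n(t_2)\mu_{n(t)}^{1/r}\ge\frac12\Tr\Gamma^{1/r}$. Now let $t_2$ decrease to $t$.
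\end{proof}

\section{Factorization of $\psi$}
\label{sec:fac}

We describe a configuration by its \emph{height function}
\begin{align*}
h(x)=\#\{j:x_j\le x\}-x,\qquad0\le x\le N .
\end{align*}
It vanishes at $0$ and $N$, so it is a function on $\T$, and $|h|\le N$. On $A$ it depends only on $X$. On $B$ it equals $N-x-\#\{j:x_j>x\}$, so it depends only on $Y$.

We need two facts about $\Prob$. Both are consequences of the Morris integral, and are derived in Appendix \ref{sec:app}.

\begin{prop}
\label{prop:prob}
\begin{enumerate}
\item[(i)] $\Prob(\sup|h|>L^3)\le e^{-cL^5}$.
\item[(ii)] There is $a_0=a_0(\lambda)>0$ such that the $n$-point correlation functions of $\Prob$ obey $\rho_n(x_1,\dots,x_n)\le C^n$ whenever $x_1,\dots,x_n$ lie in an arc of length $a_0$.
\end{enumerate}
\end{prop}

The natural coordinate is $u(x)=\log\dd(x)-\log\dd(x-\ell)$. It maps each of $A$ and $B$ diffeomorphically onto $\R$, and $|u'(x)|=D/(\dd(x)\dd(x-\ell))$. For a function $f$ on $\T$ we write $f_A$, $f_B$ for its restrictions to the two arcs, regarded as functions of $u$. Set
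\begin{align*}
\kappa(u)=\frac1{4\cosh^2(u/2)},\qquad\kappa_0(u)=\frac1{4\sinh^2(u/2)} .
\end{align*}
Ptolemy's theorem for the points $0,\ell,x,y$ gives
\begin{align}
\label{eq:mob}
\frac1{\dd(x-y)^2}=|u'(x)u'(y)|\times
\begin{cases}
\kappa_0(u(x)-u(y)),&x,y\text{ in the same arc},\\
\kappa(u(x)-u(y)),&x,y\text{ in different arcs}.
\end{cases}
\end{align}
Let $\varrho(x)$ be the distance in $\T$ from $x$ to $\{0,\ell\}$. Differentiation, and the triangle inequality for the chords $\dd(x)$, $\dd(x-\ell)$ and $D$, show that
\begin{align}
\label{eq:u}
|u^{(j)}|\le C\varrho^{-j}\ \ (j=1,2,3),\qquad\varrho\ge\frac D{1+e^{|u|}},\qquad\frac1{|u'|}\le4De^{-|u|}\ \text{ if }|u|\ge1 .
\end{align}

\begin{lem}
\label{lem:fac}
Let $E$ be a rectangle, and fix $(X^0,Y^0)\in E$ with height function $h^0$. For $(X,Y)\in E$ put $f=h_A-h^0_A$ and $g=h_B-h^0_B$. Then
\begin{align*}
\psi(X,Y)=\cA(X)\cB(Y)e^{\lambda\cK(f,g)},\qquad\cK(f,g)=\iint f(u)g(u')\kappa(u-u')\,du\,du',
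\end{align*}
where $\cA(X)=\psi(X,Y^0)$ and $\cB(Y)=\psi(X^0,Y)/\psi(X^0,Y^0)$.
\end{lem}

\begin{proof}
By \eqref{eq:psi}, the logarithm of $\psi/(\cA\cB)$ is $\lambda\int_A\int_B\log\dd(x-y)\,d(h-h^0)(y)\,d(h-h^0)(x)$. The function $h-h^0$ vanishes near $0$ and $\ell$, because $X$ and $X^0$ have equally many particles. Integrate by parts in both variables, and use $\partial_x\partial_y\log\dd(x-y)=\dd(x-y)^{-2}$ and \eqref{eq:mob}.
\end{proof}

\section{Schatten classes and integral operators}
\label{sec:sp}

For a compact operator $T$ with singular values $s_n(T)$, let $\norm T_q=(\sum_ns_n(T)^q)^{1/q}$ and $\norm T_\infty=s_1(T)$. This quantity is non-increasing in $q$, and $\norm T_2$ is the $L^2$ norm of the kernel. For $q\in[p,\infty]$ we have the $p$-triangle inequality
\begin{align}
\label{eq:tri}
\Big\lVert\sum_jT_j\Big\rVert_q^p\le\sum_j\norm{T_j}_q^p ,
\end{align}
see \cite{mcc} and \cite[Chapter 11]{bs87}. Since $s_n(T)\le\norm T_2$, we also have
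\begin{align}
\label{eq:int}
\norm T_q^p\le\norm T_p^p\le\norm T_2^{p/2}\norm T_{p/2}^{p/2}.
\end{align}
Weights act by composition with multiplication operators, so
\begin{align}
\label{eq:wt}
\norm{a(X)T(X,Y)b(Y)}_q\le\sup_{X,Y}|a(X)b(Y)|\;\norm T_q .
\end{align}
In particular, restricting a kernel to a product set does not increase $\norm{\cdot}_q$.

The next lemma removes variables on which a cross factor does not depend. It is a version of the argument in \cite[Lemma 5.3]{hea}.

\begin{lem}
\label{lem:red}
Let $\cA,\cB\ge0$ be square integrable on two measure spaces, and let $\xi,\eta$ be bounded measurable maps from these spaces to $\R^n$. Suppose that the images of $\cA^2dX$ and $\cB^2dY$ under $\xi$ and $\eta$ have densities $a^2$ and $b^2$. Then, for continuous $k$, the kernels
\begin{align*}
\cA(X)\,k(\xi(X),\eta(Y))\,\cB(Y)\qquad\text{and}\qquad a(x)\,k(x,y)\,b(y)
\end{align*}
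have the same non-zero singular values.
\end{lem}

\begin{proof}
The map $U\phi=\cA\cdot(\phi/a)\circ\xi$ is an isometry on $L^2(\{a>0\})$. Define $V$ in the same way from $\cB$, $b$ and $\eta$. If $T$ is the second operator, then the first is $UTV^*$.
\end{proof}

\section{Multipliers}
\label{sec:mult}

For a function $\Theta$ on a product set, define
\begin{align*}
[\Theta]=\inf\Big\{\sum_k\big(\sup|a_k|\,\sup|b_k|\big)^p\ :\ \Theta(X,Y)=\sum_ka_k(X)b_k(Y)\Big\}.
\end{align*}
This functional is subadditive and submultiplicative.

\begin{lem}
\label{lem:exp}
If $[\Theta]\le1$, then $|\Theta|\le1$ and $\norm{e^\Theta T}_q\asymp\norm T_q$ for every kernel $T$ and every $q\in[p,\infty]$. Here $e^\Theta T$ is the pointwise product.
\end{lem}

\begin{proof}
The first claim holds because $p\le1$. By \eqref{eq:tri} and \eqref{eq:wt} we have $\norm{\Lambda T}_q^p\le[\Lambda]\norm T_q^p$ for any $\Lambda$. Finally, $[e^{\pm\Theta}]\le\sum_n(n!)^{-p}$.
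\end{proof}

We now look for rectangles on which this lemma applies to part of $\cK$. Let $\Delta$ be a large integer, and set
\begin{align*}
\eps=2^{-\Delta},\qquad w_1=\lceil\log D+8\Delta/p\rceil .
\end{align*}
Divide $A\cap\{|u|>w_1\}$ into \emph{cells}, on each of which $u$ runs over a dyadic interval of length $\eps$. The \emph{pattern} $\pi$ of $X$ is the list of the numbers of particles in the cells. There are countably many patterns, and $\Prob(\pi)$ denotes the probability of $\pi$.

\begin{lem}
\label{lem:pat}
If $\Delta$ is large enough, then $\sum_\pi\Prob(\pi)^{p/2}\le4$.
\end{lem}

\begin{proof}
Write $\pi=(\pi_0,\pi_\ell)$ according to the two ends of $A$, and consider one end. By \eqref{eq:u}, its cells fill an arc of length at most $4\eps^{8/p}\le\min\{a_0,1\}$. The $1/\eps$ cells $\mathfrak c$ on which $w_1+k\le|u|\le w_1+k+1$ have length $|\mathfrak c|\le4\eps^{8/p}e^{-k}$. Hence $\sum_{\mathfrak c}(C|\mathfrak c|)^{p/4}\le C'\eps\le\frac12$.

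If the occupied cells of $\pi_0$ are $\mathfrak c_1,\dots,\mathfrak c_n$, listed with multiplicity, then $\Prob(\pi_0)\le\prod_iC|\mathfrak c_i|$ by Proposition \ref{prop:prob}(ii). Therefore $\sum\Prob(\pi_0)^{p/4}\le\sum_{n\ge0}2^{-n}=2$, and the same holds for $\pi_\ell$. It remains to note that $\Prob(\pi)^2\le\Prob(\pi_0)\Prob(\pi_\ell)$.
\end{proof}

Away from the cells we use local Taylor expansions, as in the fast multipole method \cite{gr}. With $I_n=[n,n+1]$, let
\begin{align*}
m_{nj}(f)=\int_{I_n}f(u)\big(u-n-\tfrac12\big)^j\,du,\qquad\text{so that}\quad|m_{nj}(f)|\le2^{-j}\int_{I_n}|f| .
\end{align*}
Take an integer $0\le w\le w_1$, and put $J=[-w,w]$ and $W=2w$. Let $\bm(X)$ be the vector with entries
\begin{align}
\label{eq:m}
m_{nj}(h_A),\qquad0\le j\le\Delta,\quad I_n\subset\{w-\Delta\le|u|\le w_1\}.
\end{align}
We compare $\cK$ with its periodic version
\begin{align*}
\cK_J(f,g)=\int_J\int_Jf(u)g(u')\sum_{k\in\Z}\kappa(u-u'+kW)\,du\,du',
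\end{align*}
which is taken to be zero if $w=0$.

\begin{lem}
\label{lem:mult}
Let $H\ge1$. Let $E$ be a rectangle on which the pattern is constant, $\sup|h|\le H$, and each entry of $\bm$ varies by at most $4\eps$. With $f$ and $g$ as in Lemma \ref{lem:fac}, we have on $E$
\begin{align*}
[\cK(f,g)-\cK_J(f,g)]\le Cw_1\Delta H^2\eps^p .
\end{align*}
\end{lem}

\begin{proof}
The function $\kappa(z)$ is holomorphic and $O(e^{-|\operatorname{Re}z|})$ for $|\operatorname{Im}z|\le2$. So on each square $I_n\times I_{n'}$ the kernel of $\cK-\cK_J$ extends holomorphically to the polydisc of radius one about the centre. Let $k_{nn'}$ be its supremum there, and let $a_n$ be the distance from $I_n$ to $\R\setminus J$. If both intervals lie in $J$, only the terms $k\ne0$ of the periodic sum remain, and $k_{nn'}\le Ce^{-a_n-a_{n'}}$. Otherwise $k_{nn'}\le Ce^{-|n-n'|}$. In all cases, $\sum_{n'}k_{nn'}^p\le Ce^{-pa_n}$.

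Taylor expansion writes $\cK-\cK_J$ as a sum of the products $m_{nj}(f)m_{n'j'}(g)$, with coefficients bounded by $k_{nn'}$. Since $|g|\le2H$,
\begin{align*}
[\cK-\cK_J]\le CH^p\sum_ne^{-pa_n}\sum_{j\ge0}\sup_E|m_{nj}(f)|^p .
\end{align*}
The double sum has three parts. The terms with $a_n\ge\Delta$ contribute at most $CH^p\eps^p$. Each of the at most $2w_1$ indices $n$ in \eqref{eq:m} contributes at most $C\Delta\eps^p$ from $j\le\Delta$, and at most $CH^p\eps^p$ from $j>\Delta$.

The remaining intervals $I_n$ are unions of cells. As $X$ and $X^0$ have the same pattern and equally many particles, $f$ vanishes at the ends of every cell. Hence $\int_{I_n}|f|\le\eps\nu_n$, where $\nu_n$ is the number of particles of the pattern in $I_n$. The cells fill two arcs of length at most one, so $\sum_n\nu_n^p\le\sum_n\nu_n\le CH$. These terms therefore contribute at most $CH\eps^p$.
\end{proof}

A first consequence is a rough bound, which will let us discard very improbable sets. Since $p$ is arbitrary, it also holds with $p/2$ in place of $p$.

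\begin{cor}
\label{cor:rough}
$\norm\psi_p\le e^{CL^3}$.
\end{cor}

\begin{proof}
Take $w=0$, $H=N$ and $\Delta=\lceil6L/p\rceil$. Divide the configurations into rectangles $E$ according to $K$, the pattern $\pi$, and the entries of $\bm$ rounded to multiples of $\eps$. Each pattern gives at most $e^{CL^3}$ rectangles. On each of them $[\lambda\cK]\le1$, by Lemma \ref{lem:mult}. The kernel $1_E\cA\cB$ has rank one, so Lemmas \ref{lem:fac} and \ref{lem:exp} give $\norm{1_E\psi}_p\le C\norm{1_E\psi}_2\le C\Prob(\pi)^{1/2}$. Now sum, using \eqref{eq:tri} and Lemma \ref{lem:pat}.
\end{proof}

\section{Gaussian kernels}
\label{sec:gauss}

For the rest of the paper we fix
\begin{align}
\label{eq:par}
\Delta=\Big\lceil\frac{100\,\tau}{p\log2}\Big\rceil,\qquad w=\lfloor\log D\rfloor-3\Delta .
\end{align}
Then $\eps^p\le L^{-100}$ and $W=2\log D+O(\tau)$, with $W\le2L$. By \eqref{eq:u}, we have $\varrho\ge\eps^{-3}$ wherever $|u|\le w$.

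Let $\cT$ be the space of real trigonometric polynomials of period $W$ with frequencies $s\in(2\pi/W)\Z$, $|s|\le\Delta$. It carries the inner product of $L^2(J)$, whose norm we write as $\norm\cdot$. We have $\dim\cT\le W\Delta\le L^2$. The Cauchy--Schwarz and Bernstein inequalities give
\begin{align}
\label{eq:bern}
\sup|t|\le\Delta^{1/2}\norm t,\qquad\sup|t^{(j)}|\le\Delta^j\sup|t|,\qquad t\in\cT .
\end{align}
Let $\cV\subset\cT$ consist of the polynomials that vanish to order $M=10\Delta^2$ at $w$, and hence at $-w$. Its codimension is at most $M$. If $t\in\cV$ and $u$ is at distance $a\le\Delta$ from $\{\pm w\}$, then Taylor's theorem gives
\begin{align}
\label{eq:seam}
|t(u)|\le\frac{(\Delta a)^M}{M!}\sup|t|\le\eps^2\,\frac a\Delta\,\sup|t| .
\end{align}

We use the Fourier integrals
\begin{align}
\label{eq:ft}
\int\kappa(u)\cos(su)\,du=\frac{\pi s}{\sinh\pi s},\qquad1+\int\kappa_0(u)(1-\cos(su))\,du=\pi s\coth\pi s .
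\end{align}
Let $\sC$ and $\sS$ be the Fourier multipliers on $\cT$ with these two symbols, respectively. For $\zeta=(\xi,\eta)\in\cT^2$ define the quadratic form
\begin{align*}
\cQ(\zeta)=\langle\xi,\sS\xi\rangle+\langle\eta,\sS\eta\rangle-2\langle\xi,\sC\eta\rangle .
\end{align*}
Note that $0<\sC\le1$ and $0\le\cQ(\zeta)\le C\Delta\norm\zeta^2$. Let $\sB$ be the ball of radius $L^{10}$ about the origin in $\cV$.

\begin{lem}
\label{lem:gauss}
Let $\zeta_0\in\cT^2$ with $\norm{\zeta_0}\le2L^4$, and consider the kernel
\begin{align*}
G(z)=\exp\big(-\tfrac\lambda2\cQ(\zeta_0+z)\big),\qquad z=(z_A,z_B)\in\cV\times\cV .
\end{align*}
For $q\in[p,\infty]$, the ratio $R_q=\norm G_q/\norm G_2$ does not depend on $\zeta_0$, and
\begin{align}
\label{eq:Rq}
\log R_q=\frac W6\Big(\frac1{q^2}-\frac14\Big)+O(\tau^3).
\end{align}
Moreover, $\norm G_q\le C\norm{1_{\sB\times\sB}G}_q$.
\end{lem}

\begin{proof}
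The symbol of $\sS-\sC$ is $\pi s\tanh(\pi s/2)$, which is at least $cW^{-2}$ at the non-zero frequencies. Let $t\in\cV$ have mean value $\bar t$. From $t(w)=0$ and \eqref{eq:bern} we get $|\bar t|\le\Delta^{1/2}\norm{t-\bar t}$, so $\norm t^2\le(1+W\Delta)\norm{t-\bar t}^2$. It follows that
\begin{align}
\label{eq:coer}
\langle t,(\sS-\sC)t\rangle\ge L^{-4}\norm t^2\ \text{ on }\cV,\qquad\cQ(z)\ge L^{-4}\norm z^2\ \text{ on }\cV^2 .
\end{align}
Completing the square, $G(z)$ is a constant multiple of $\exp(-\frac\lambda2\cQ(z-z^*))$, where $z^*\in\cV^2$ and $\norm{z^*}\le L^9$. Translations do not change singular values.

Diagonalize the forms of $\sS$ and $\sC$ on $\cV$ simultaneously, and write the ratios of their diagonal entries as $\cosh\omega_i$, with $\omega_i>0$. After a rescaling, which absorbs $\lambda$, the kernel becomes a tensor product of the Mehler kernels
\begin{align*}
\exp\Big(-\frac{x^2+y^2}2\coth\omega_i+\frac{xy}{\sinh\omega_i}\Big).
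\end{align*}
The eigenvalues of such a kernel are proportional to $e^{-n\omega_i}$, $n\ge0$. Hence
\begin{align*}
\log\frac{\norm G_q}{\norm G_\infty}=\sum_i\varphi_q(\omega_i),\qquad\varphi_q(\omega)=-\frac1q\log(1-e^{-q\omega}),
\end{align*}
where $\varphi_q(\omega)$ is positive and decreasing in both $q$ and $\omega$.

Let $q\ge p/2$. By \eqref{eq:coer} we have $\omega_i\ge cL^{-2}$, so each term of the sum is $O(\tau)$. On the whole of $\cT$, the numbers corresponding to the $\omega_i$ are $\pi|s|$. By the min--max principle, the two increasing sequences interlace with a shift of at most $M$ places. Comparing sum and integral, we find
\begin{align*}
\sum_i\varphi_q(\omega_i)=\sum_{0<|s|\le\Delta}\varphi_q(\pi|s|)+O(M\tau)=\frac W{\pi^2}\int_0^\infty\varphi_q(\omega)\,d\omega+O(\tau^3)=\frac W{6q^2}+O(\tau^3).
\end{align*}
This proves \eqref{eq:Rq}, even for $q\ge p/2$. In particular $|\log R_q|\le CL$.

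The normalization of $G^2$ is a Gaussian density in dimension at most $2L^2$, with mean $z^*$ and covariance at most $CL^4$. So $G'=G-1_{\sB\times\sB}G$ obeys $\norm{G'}_2\le e^{-L^2}\norm G_2$. Also $\norm{G'}_{p/2}\le C\norm G_{p/2}\le e^{CL}\norm G_2$. By \eqref{eq:int} we get $\norm{G'}_q^p\le\frac12\norm G_q^p$, and the last claim follows from \eqref{eq:tri}.
\end{proof}

\section{Displacements}
\label{sec:disp}

Let $\Pi$ denote restriction to $J$ followed by the orthogonal projection onto $\cT$. To each configuration we attach
\begin{align*}
\zeta=(\xi,\eta)=(\Pi h_A,\Pi h_B)\in\cT^2 .
\end{align*}
Here $\xi$ depends only on $X$, and $\eta$ only on $Y$. We show that $\zeta$ can be translated along $\cV^2$ by moving the particles, and that $\Prob$ then changes as the Gaussian weight $e^{-\lambda\cQ}$ would.

\begin{lem}
\label{lem:disp}
Let $t=(t_A,t_B)\in\cV^2$ with $\norm{t_A},\norm{t_B}\le2L^{10}$. There is an increasing diffeomorphism $\Phi$ of $\T$, equal to the identity outside $\{|u|<w\}$, with the following properties. Let $\bx$ be a configuration with $\sup|h|\le L^3$, and mark with a tilde the quantities belonging to $\tilde\bx=(\Phi(x_1),\dots,\Phi(x_N))$. Then
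\begin{enumerate}
\item[(i)] $\sup|\tilde h|\le L^{12}$ and $\norm{\tilde\zeta-\zeta-t}\le\eps^2$, and each entry of $\tilde\bm-\bm$ is at most $\eps$ in modulus;
\item[(ii)] $\displaystyle\log\frac{\psi(\tilde\bx)^2\prod_j\Phi'(x_j)}{\psi(\bx)^2}=-\lambda\cQ(\zeta+t)+\lambda\cQ(\zeta)+O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Define $v$ on $\T$ by $v_A=1_Jt_A$ and $v_B=1_Jt_B$. Then $v\in C^3$, and \eqref{eq:u} and \eqref{eq:bern} give
\begin{align}
\label{eq:v}
|v^{(j)}|\le L^{11}\varrho^{-j}\quad(0\le j\le3),\qquad\varrho\ge\eps^{-3}\ \text{ on the support of }v .
\end{align}
We take $\Phi(x)=x-v(x)$, and will often use $\int_{\{\varrho\ge r\}}\varrho^{-2}\,dx\le4/r$.

\emph{Step 1: proof of (i).} We have $\tilde h\circ\Phi=h+v$, which gives the bound on $\tilde h$. Let $\phi$ be $C^1$ on a subinterval of $J$ and zero elsewhere, with $|\phi|,|\phi'|\le2\Delta$ on that subinterval. Put $\chi=(\phi\circ u)|u'|$ on $A$. By \eqref{eq:u}, the total variation of $\chi$ is at most $C\Delta\eps^3$. Also $\int|\chi|\le2W\Delta$. A change of variables gives
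\begin{align*}
\Big|\int(\tilde h_A-h_A-v_A)\phi\,du\Big|&=\Big|\int_A(h+v)\big((\chi\circ\Phi)\Phi'-\chi\big)\,dx\Big|\\
&\le C\sup|h+v|\,\big(\Delta\eps^3\sup|v|+W\Delta\sup|v'|\big)\le L^{24}\eps^3 .
\end{align*}
The same holds on $B$. Letting $\phi$ run through the real Fourier basis of $\cT$, we obtain the bound on $\tilde\zeta$. The entries of $\bm$ with $I_n\not\subset J$ do not change. For the others, take $\phi=1_{I_n}(u-n-\frac12)^j$ and note that $|v_A|\le L^{11}\eps^2$ on $I_n$, by \eqref{eq:seam}.

\emph{Step 2: a kernel estimate.} Let
\begin{align*}
\Xi(x,y)=\log\frac{\dd(\Phi(x)-\Phi(y))}{\dd(x-y)},\qquad\Omega=\partial_x\partial_y\Xi=\frac{\Phi'(x)\Phi'(y)}{\dd(\Phi(x)-\Phi(y))^2}-\frac1{\dd(x-y)^2}.
\end{align*}
The function $\Xi$ is $C^2$, with $\Xi(x,x)=\log\Phi'(x)$. We claim that
\begin{align}
\label{eq:Om}
\iint|\Omega|\,dx\,dy\le CL^{11}\eps^3 .
\end{align}
Note that $\Omega$ is symmetric, and vanishes unless $x$ or $y$ lies in the support of $v$. Write $|x-y|$ for the distance in $\T$.

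If $|x-y|\le\varrho(x)/2$, we use
\begin{align*}
\Xi(x,y)=\log\int_0^1\Phi'(y+r(x-y))\,dr+\sigma(\Phi(x)-\Phi(y))-\sigma(x-y).
\end{align*}
Here $\sigma(x)=\log(\dd(x)/|x|)$ obeys $|\sigma''|\le CN^{-2}$ and $|\sigma'''|\le CN^{-3}$ for $|x|\le N/2$. By \eqref{eq:v} and $\varrho\le N$, this gives $|\Omega|\le CL^{11}\varrho(x)^{-3}$. In this region $\Omega=0$ unless $\varrho(x)\ge\eps^{-3}/2$. So this region and its mirror image contribute at most $CL^{11}\eps^3$.

Elsewhere $|x-y|>\frac12\max\{\varrho(x),\varrho(y)\}$, and $|v(x)|+|v(y)|\le\frac12|x-y|$ by \eqref{eq:v}. Then
\begin{align*}
|\Omega|\le C\,\frac{|v'(x)|+|v'(y)|}{|x-y|^2}+C\,\frac{|v(x)|+|v(y)|}{|x-y|^3}.
\end{align*}
Integrating the terms with $v(x)$ and $v'(x)$ first over $y$, and the others first over $x$, we get the same bound. This proves \eqref{eq:Om}.

\emph{Step 3: the change of energy.} The counting measure of $\bx$ is $d\nu=dx+dh$. The left-hand side of (ii) equals
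\begin{align}
\label{eq:U}
\lambda\iint\Xi\,d\nu\,d\nu+(1-\lambda)\int\log\Phi'\,d\nu .
\end{align}
Since $\int v'\,dx=0$, the last integral is bounded by $C\int(|v'|^2+|hv''|)\,dx\le CL^{22}\eps^3$.

For $f\in C^2(\T)$ and $g$ of bounded variation, let
\begin{align*}
Q(f,g)=\frac12\iint\frac{(f(x)-f(y))(g(x)-g(y))}{\dd(x-y)^2}\,dx\,dy=-\iint\log\dd(x-y)\,df(x)\,dg(y).
\end{align*}
The two expressions agree, as one sees from Fourier series. Write $f^\Phi=f\circ\Phi^{-1}$. The images of $dx$ and $dh$ under $\Phi$ are $dx+dv^\Phi$ and $dh^\Phi$, and $\int\log\dd(x-y)\,dx$ does not depend on $y$. Therefore
\begin{align*}
\iint\Xi\,d\nu\,d\nu=-Q(v^\Phi,v^\Phi)-2Q(v^\Phi,h^\Phi)+\iint h(x)h(y)\Omega(x,y)\,dx\,dy .
\end{align*}
A change of variables shows that $|Q(f^\Phi,g^\Phi)-Q(f,g)|\le2\sup|f|\sup|g|\iint|\Omega|$. By \eqref{eq:Om}, the quantity \eqref{eq:U} is thus
\begin{align}
\label{eq:U2}
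-\lambda Q(v,v)-2\lambda Q(v,h)+O(L^{33}\eps^3).
\end{align}

\emph{Step 4: passage to $\cQ$.} By \eqref{eq:mob} and $\int\kappa=1$,
\begin{align*}
Q(v,h)=\int h_A\,(\mathcal Sv_A-\kappa*v_B)\,du+\int h_B\,(\mathcal Sv_B-\kappa*v_A)\,du,
\end{align*}
where $\mathcal Sf(u)=f(u)+\mathrm{p.v.}\int(f(u)-f(u'))\kappa_0(u-u')\,du'$. By \eqref{eq:ft}, the operators $\mathcal S$ and $\kappa*{}$ act on the periodic function $t_A$ as $\sS$ and $\sC$. We have $\kappa\le\kappa_0$ and $\int_a^\infty\kappa_0=(e^a-1)^{-1}$. If $a(u)$ is the distance from $u$ to $\{\pm w\}$, it follows that
\begin{align*}
\int\big(|\mathcal Sv_A-1_J\sS t_A|+|\kappa*v_A-1_J\sC t_A|\big)\,du\le4\int_\R\frac{|t_A(u)|}{e^{a(u)}-1}\,du\le CL^{11}\eps .
\end{align*}
In the last step we used \eqref{eq:seam} for $a\le\Delta$. The same holds for $t_B$. Hence $Q(v,h)=\cQ(t,\zeta)+O(L^{14}\eps)$, where $\cQ(\cdot,\cdot)$ is the bilinear form of $\cQ$. Replacing $h$ by $v$ gives $Q(v,v)=\cQ(t)+O(L^{22}\eps)$. Inserting these in \eqref{eq:U2} proves (ii).
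\end{proof}

\section{Proof of Proposition \ref{prop:main}}
\label{sec:proof}

Call a configuration \emph{regular} if $\sup|h|\le L^3$. Write $\xi=\xi^\parallel+\xi^\perp$, with $\xi^\parallel\in\cV$ and $\xi^\perp$ in the orthogonal complement $\cV^\perp\subset\cT$, and do the same for $\eta$. For a regular configuration we have $|K-\ell|\le L^3$ and $\norm\xi,\norm\eta\le L^4$, and the $O(\Delta^2)$ entries of $\bm$ lie in $[-L^3,L^3]$.

Choose an $\eps$-net, in the maximum norm, for these values of $\bm$. Choose also an $\eps$-net of the ball of radius $L^4$ in $\cV^\perp$. Since $\dim\cV^\perp\le10\Delta^2$, both nets can be taken with at most $e^{C\tau^3}$ points. To a regular configuration we assign the label
\begin{align*}
\iota=(K,\pi,\bm_0,\xi_0,\eta_0),
\end{align*}
where $\pi$ is the pattern, and $\bm_0$, $\xi_0$, $\eta_0$ are the net points nearest to $\bm$, $\xi^\perp$, $\eta^\perp$. Ties are broken by a fixed ordering. The set $E_\iota$ of regular configurations with label $\iota$ is a rectangle, and we keep only the labels for which it is not empty.

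Let $E_\iota^+\supset E_\iota$ be the rectangle of all configurations with the same $K$ and $\pi$ for which
\begin{align*}
\sup|h|\le L^{12},\qquad\max|\bm-\bm_0|\le2\eps,\qquad\norm{\xi^\perp-\xi_0}\le2\eps,\qquad\norm{\eta^\perp-\eta_0}\le2\eps .
\end{align*}
Each pattern occurs in at most $e^{C\tau^3}$ labels, so Lemma \ref{lem:pat} gives
\begin{align}
\label{eq:sum}
\sum_\iota\norm{1_{E_\iota^+}\psi}_2^p\le e^{C\tau^3}.
\end{align}

On each of these rectangles, $\psi$ can be replaced by a kernel on $\cV\times\cV$. Let $V_\delta$ be the volume of a ball of radius $\delta$ in $\cV$.

\begin{lem}
\label{lem:F}
Let $E$ be $E_\iota$ or $E_\iota^+$, and let $0<\delta\le2\eps$. There is a bounded, compactly supported kernel of the form
\begin{align}
\label{eq:form}
F(z)=a(z_A)\,b(z_B)\,e^{\lambda\langle z_A,\sC z_B\rangle},\qquad a,b\ge0,
\end{align}
such that $\norm F_q\asymp\norm{1_E\psi}_q$ for all $q\in[p,\infty]$, and, for all $z\in\cV^2$,
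\begin{align}
\label{eq:dens}
F(z)^2\asymp V_\delta^{-2}\,\Prob\big(E\cap\{\norm{\xi^\parallel-z_A}<\delta,\ \norm{\eta^\parallel-z_B}<\delta\}\big).
\end{align}
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:fac} on $E$. By Lemma \ref{lem:mult} with $H=L^{12}$, we have $[\cK-\cK_J]\le L^{26}\eps^p$. The form $\cK_J$ is diagonal in the real Fourier basis of $L^2(J)$, with entries $\pi s/\sinh\pi s\le Ce^{-3|s|}$. The Fourier coefficients of $f$ and $g$ are at most $L^{13}$ in modulus. Summing over $|s|>\Delta$, we get
\begin{align*}
[\cK_J(f,g)-\langle\Pi f,\sC\Pi g\rangle]\le CWL^{26}\eps^p .
\end{align*}

Next, adjoin variables $y_A$ and $y_B$ to $X$ and $Y$, each ranging over the ball of radius $\delta$ about the origin in $\cV$. The kernel $V_\delta^{-1}1_E\psi$, regarded as constant in $y_A$ and $y_B$, has the same non-zero singular values as $1_E\psi$. Put
\begin{align*}
z_A=\xi^\parallel(X)+y_A,\qquad z_B=\eta^\parallel(Y)+y_B,\qquad z_A^0=\xi^\parallel(X^0),\qquad z_B^0=\eta^\parallel(Y^0).
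\end{align*}
Then $\Pi f$ and $\Pi g$ differ from $z_A-z_A^0$ and $z_B-z_B^0$ by vectors of norm at most $6\eps$. Expanding in an orthonormal basis of $\cT$ gives
\begin{align*}
[\langle\Pi f,\sC\Pi g\rangle-\langle z_A-z_A^0,\sC(z_B-z_B^0)\rangle]\le CL^{15}\eps^p .
\end{align*}
Since $\eps^p\le L^{-100}$, the three estimates show that on $E$
\begin{align}
\label{eq:split}
\psi=\cA(X)\,\cB(Y)\exp\big(\lambda\langle z_A-z_A^0,\sC(z_B-z_B^0)\rangle\big)\,e^\Theta,\qquad[\Theta]\le1 .
\end{align}

The exponential factors are bounded below on $E$, so $\cA$ and $\cB$ are square integrable there. We remove $e^\Theta$ by Lemma \ref{lem:exp}, and apply Lemma \ref{lem:red} to the maps $z_A$ and $z_B$. The image of $V_\delta^{-1}\cA^2\,dX\,dy_A$ has the density $V_\delta^{-1}\int\cA^2\,dX$, where the integral is over those $X\in E_A$ with $\norm{\xi^\parallel(X)-z_A}<\delta$. The same holds for $\cB$. The resulting kernel $F$ has the form \eqref{eq:form}. Finally, \eqref{eq:dens} follows from \eqref{eq:split} and $|\Theta|\le1$.
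\end{proof}

\begin{prop}
\label{prop:block}
For every label $\iota$ and every $q\in[p,\infty]$,
\begin{align*}
\norm{1_{E_\iota}\psi}_q\le CR_q\norm{1_{E_\iota^+}\psi}_2,\qquad\norm{1_{E_\iota^+}\psi}_q\ge cR_q\norm{1_{E_\iota}\psi}_2 .
\end{align*}
\end{prop}

\begin{proof}
Let $F$ and $F^+$ be the kernels of Lemma \ref{lem:F} for $E_\iota$ with $\delta=\eps$, and for $E_\iota^+$ with $\delta=\eps+\eps^2$. Let $G$ be the kernel of Lemma \ref{lem:gauss} with $\zeta_0=(\xi_0,\eta_0)$. All three have the form \eqref{eq:form}, and $F$ is supported in $\sB\times\sB$.

Take $z,z'\in\sB\times\sB$, and apply Lemma \ref{lem:disp} with $t=z'-z$. The map $\bx\mapsto\tilde\bx$ preserves $K$ and the pattern. By part (i), it sends the event in \eqref{eq:dens} for $F(z)$ into the event for $F^+(z')$. On the first of these events we have $\norm{\zeta-\zeta_0-z}\le4\eps$, and so
\begin{align*}
\cQ(\zeta+t)-\cQ(\zeta)=\cQ(\zeta_0+z')-\cQ(\zeta_0+z)+O(1).
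\end{align*}
Also $V_{\eps+\eps^2}\le2V_\eps$, because $\dim\cV\le L^2$. Part (ii) and the change of variables formula now give
\begin{align*}
\frac{F(z)}{G(z)}\le C\,\frac{F^+(z')}{G(z')},\qquad z,z'\in\sB\times\sB .
\end{align*}
With $\gamma=\sup F/G$, this says that $F\le\gamma G$ and $\gamma1_{\sB\times\sB}G\le CF^+$ pointwise.

The quotient of two kernels of the form \eqref{eq:form} is a product of weights. By \eqref{eq:wt}, these pointwise inequalities therefore pass to the Schatten norms. Using the last claim of Lemma \ref{lem:gauss}, we obtain
\begin{align*}
\norm{1_{E_\iota}\psi}_q\le C\gamma\norm G_q\le C'\norm{1_{E_\iota^+}\psi}_q,\qquad q\in[p,\infty].
\end{align*}
Combining these inequalities for the given $q$ with those for $q=2$ proves both claims.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Let $\psi_0=\sum_\iota1_{E_\iota}\psi$. This is the restriction of $\psi$ to the product set $\{\sup|h_A|\le L^3\}\times\{\sup|h_B|\le L^3\}$. Hence $\norm{\psi-\psi_0}_{p/2}\le e^{CL^3}$ by Corollary \ref{cor:rough}, while $\norm{\psi-\psi_0}_2\le e^{-cL^5}$ by Proposition \ref{prop:prob}(i). From \eqref{eq:int} and $R_q\ge e^{-CL}$ we get $\norm{\psi-\psi_0}_q\le R_q$. Now \eqref{eq:tri}, Proposition \ref{prop:block} and \eqref{eq:sum} give
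\begin{align*}
\norm\psi_q^p\le R_q^p+CR_q^p\sum_\iota\norm{1_{E_\iota^+}\psi}_2^p\le e^{C\tau^3}R_q^p .
\end{align*}

For the lower bound, note that $\sum_\iota\norm{1_{E_\iota}\psi}_2^2\ge\frac12$. In view of \eqref{eq:sum}, some label has $\norm{1_{E_\iota}\psi}_2\ge e^{-C\tau^3}$. For this label,
\begin{align*}
\norm\psi_q\ge\norm{1_{E_\iota^+}\psi}_q\ge ce^{-C\tau^3}R_q .
\end{align*}
Thus $\log\norm\psi_q=\log R_q+O(\tau^3)$. The result follows from \eqref{eq:Rq} and $W=2\log D+O(\tau)$.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:prob}}
\label{sec:app}

We use the Morris integral \cite[Section 4.1]{for}. In this appendix $\Gamma$ is the gamma function. For $\lambda>0$ and complex $a,b$ with $\operatorname{Re}(a+b)>-1$,
\begin{align*}
M_n(a,b)&:=\int_{[-\frac12,\frac12]^n}\prod_{j=1}^ne^{\pi i(a-b)\theta_j}|1+e^{2\pi i\theta_j}|^{a+b}\prod_{j<k}|e^{2\pi i\theta_j}-e^{2\pi i\theta_k}|^{2\lambda}\,d\theta\\
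&\phantom{:}=\prod_{j=0}^{n-1}\frac{\Gamma(1+\lambda j+a+b)\,\Gamma(1+\lambda(j+1))}{\Gamma(1+\lambda j+a)\,\Gamma(1+\lambda j+b)\,\Gamma(1+\lambda)} .
\end{align*}

\subsection{The height function}
The following use of this formula is as in \cite{ks}. Let $\theta_j(x)\in(-\frac12,\frac12]$ be congruent to $(x_j-x)/N+\frac12$ modulo one, and let $\mathfrak h(x)=\sum_j\theta_j(x)$. This function has slope $-1$ and jumps by one at each particle, so $h=\mathfrak h-\mathfrak h(0)$. Take $a=-b=-it/2\pi$ with $t$ real. Rotation invariance and the product formula for the gamma function give
\begin{align*}
\int e^{t\mathfrak h(x)}\,d\Prob=\frac{M_N(a,b)}{M_N(0,0)}=\prod_{j=0}^{N-1}\prod_{k=0}^\infty\Big(1+\frac{(t/2\pi)^2}{(1+\lambda j+k)^2}\Big)\le e^{Ct^2L}.
\end{align*}
Hence $\Prob(|\mathfrak h(x)|>L^3/3)\le2e^{-cL^5}$ for each $x$. Since $h(x)+x$ is non-decreasing, $\sup|h|$ exceeds the maximum of $|h|$ over the integers by at most one. A union bound proves (i).

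\subsection{Correlation functions}
Let $1\le n\le N$, and write $g_j=\Gamma(1+\lambda j)$ and $z_j=e^{2\pi ix_j/N}$. In the integral that defines $\rho_n$, apply H\"older's inequality to the $n$ factors $\prod_{k>n}|z_j-z_k|^{2\lambda}$, $j\le n$. By rotation invariance and $N!/(N-n)!\le N^n$,
\begin{align*}
\rho_n(x_1,\dots,x_n)\le\frac{M_{N-n}(\lambda n,\lambda n)}{M_N(0,0)}\prod_{j<k\le n}|z_j-z_k|^{2\lambda}.
\end{align*}
The products in the Morris formula telescope, leaving
\begin{align*}
\frac{M_{N-n}(\lambda n,\lambda n)}{M_N(0,0)}=g_1^n\prod_{i=0}^{n-1}\frac{g_i}{g_{n+i}}\prod_{i=1}^{n-1}\frac{g_{N+i}}{g_{N-n+i}}\le(2g_1)^n(1+2\lambda N)^{\lambda n(n-1)}.
\end{align*}
Here $g_i/g_{n+i}\le1/g_n\le2$ by log-convexity, and we used $\Gamma'(x)/\Gamma(x)\le\log x$ for the second product. If the points lie in an arc of length $a_0=1/(2\pi(1+2\lambda))$, then $|z_j-z_k|\le(1+2\lambda N)^{-1}$. Therefore $\rho_n\le(2g_1)^n$, which proves (ii).

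\end{document}
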